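\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Po}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\Dk}{\mathsf D_k}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title[Motion of line defects]{Motion of line defects in the Ginzburg-Landau approximation for the Ericksen-Leslie system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the law of motion of a planar defect loop in the Ginzburg-Landau approximation of the simplified Ericksen-Leslie system in $\R^3$ at zero Reynolds number. The solutions are mirror symmetric, and the material constants stay fixed as the core size $\e$ tends to zero. If the ratio $\lambda$ of rotational to shear viscosity is below an absolute constant, the loop moves with speed $\frac\lambda4|\log\e|\log|\log\e|$ times its curvature until it shrinks to a point. For every $\lambda>0$, this is the correct order of the speed.
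\end{abstract}
\maketitle

\section{Introduction}

The theory of Ericksen \cite{Er} and Leslie \cite{Le} describes a nematic liquid crystal by a velocity field $v$ and a unit director field $u$. For equal Frank constants and a Newtonian viscous stress, Lin-Liu \cite{LL1,LL2} replaced the constraint $|u|=1$ by a Ginzburg-Landau penalty. In dimensionless form, their system in $\R^3\times[0,\infty)$ is
\begin{align}
&\mathrm{Re}\,(\p_tv+v\cdot\na v)-\Delta v+\na P=-\lambda\na\cdot(\na u\odot\na u),\label{GL1}\\
&\na\cdot v=0,\label{GL2}\\
&\p_tu+v\cdot\na u=h:=\Delta u+\e^{-2}(1-|u|^2)u.\label{GL3}
\end{align}
Here $(\na u\odot\na u)_{ij}=\p_iu\cdot\p_ju$, $\e$ is the size of a defect core, and $\lambda>0$ is the ratio of the rotational viscosity to the shear viscosity. The Reynolds number is very small in nematics, and we assume throughout that $\mathrm{Re}=0$. We consider directors in a fixed plane, which form an invariant class, and write $u=u^1+iu^2$.

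The limit $\e\to0$ has been studied extensively for bounded energy and $\mathrm{Re}>0$. For two dimensions, see Hong-Xin \cite{HX} and Kortum \cite{Ko}. In three dimensions, Lin-Wang \cite{LW} obtained global weak solutions under a hemisphere condition, and Kortum-Wang \cite{KW} treated axisymmetric flows. Hong-Li-Xin \cite{HLX} proved convergence for as long as a strong solution of the Ericksen-Leslie system exists. Feng-Hong-Mei \cite{FHM} included the Leslie stress and showed that the convergence is smooth. A line defect has energy $\pi|\log\e|$ per unit length, so none of these results applies to it.

When $v=0$, line defects move by curvature with speed of order one; see Jerrard-Soner \cite{JS}, Lin \cite{Lin} and Bethuel-Orlandi-Smets \cite{BOS}. The problem of finding the defect law in the presence of the fluid is stated, for instance, by Shkoller \cite{Sh}. For interfaces of codimension one, the coupled limit is understood \cite{HL,AFM}. For defects of codimension two, simulations show that backflow changes the speed considerably \cite{TDY}, and Kats-Lebedev-Malinin \cite{KLM} compared a moving disclination in a film, by formal asymptotics, with a cylinder moving through a viscous fluid. In this article we prove a law of motion with fixed material constants for loops that lie in a plane.

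Write $x=(y,z)\in\R^2\times\R$, $v=(v',v^3)$, $\na'=\na_y$ and $\Hs=\{z>0\}$.

\begin{defn}
A pair $(v,u)$ is a mirror-symmetric weak solution if it solves \eqref{GL1}-\eqref{GL3} with $\mathrm{Re}=0$ in distributions and
\begin{gather*}
u-1\in L^\infty_{loc}([0,\infty);H^1)\cap L^2_{loc}([0,\infty);H^2),\quad v\in L^2_{loc}([0,\infty);\dot H^1),\quad |u|\le1,\\
u^1,\ v'\text{ are even in }z,\qquad u^2,\ v^3\text{ are odd in }z,\qquad u^2\ge0\text{ in }\Hs.
\end{gather*}
\end{defn}

Such solutions exist for all initial data in $1+H^1(\R^3)$ with these symmetries and bounds. As in \cite{LL1}, one regularizes the velocity and passes to the limit by the energy law. The maximum principle preserves both $|u|\le1$ and $u^2\ge0$.

Set
\[
L=|\log\e|,\qquad\Lambda=\log L,\qquad U=\tfrac\lambda4L\Lambda,\qquad e(u)=\tfrac12|\na u|^2+\tfrac1{4\e^2}(1-|u|^2)^2.
\]
For mirror-symmetric weak solutions $(v_\e,u_\e)$, define
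\[
\mu_\e(t)=\frac{e(u_\e(\cdot,t/U))}{\pi L}\,dx,\quad E_\e(t)=\mu_\e(t)(\R^3),\quad\Omega_\e(t)=\{y:u^1_\e(y,0,t/U)<0\}.
\]
The defect line is the boundary of $\Omega_\e(t)$. Let $\Gamma_0=\p\Omega_0$ be a smooth Jordan curve in $\{z=0\}$, and assume that
\begin{equation}\label{data}
E_\e(0)\to|\Gamma_0|,\qquad|\Omega_\e(0)\triangle\Omega_0|\to0\qquad\text{as }\e\to0.
\end{equation}
An example is $u_\e(\cdot,0)=\min\{1,\dist(\cdot,\Gamma_0)/\e\}e^{i\alpha/2}$, where $\alpha$ is the solid angle subtended by $\Omega_0$.

Our first result shows that $1/U$ is the time scale of the motion for every $\lambda$.

\begin{theorem}\label{thm1}
Let $\lambda>0$ and assume \eqref{data}. There are $c,C,t_0>0$ such that, for $0<t\le t_0$, all limit points of $E_\e(t)$ lie in $[\,|\Gamma_0|-Ct,\ |\Gamma_0|-ct\,]$. So does the perimeter of every $L^1_{loc}$ limit point of $\Omega_\e(t)$.
\end{theorem}

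Let $\Gamma_t=\p\Omega_t$ be the curve shortening flow starting from $\Gamma_0$. By Gage-Hamilton \cite{GH} and Grayson \cite{Gr}, it is smooth and embedded until $t_*=|\Omega_0|/2\pi$, when it shrinks to a point and its length tends to zero. Put $\Omega_t=\Gamma_t=\emptyset$ for $t\ge t_*$. Our main result is the exact law.

\begin{theorem}\label{thm2}
There is an absolute constant $\lambda_0>0$ such that, if $0<\lambda\le\lambda_0$ and \eqref{data} holds, then for every $t\ge0$
\[
|\Omega_\e(t)\triangle\Omega_t|\to0,\qquad\mu_\e(t)\rightharpoonup\mathcal H^1|_{\Gamma_t},\qquad E_\e(t)\to|\Gamma_t|
\]
as $\e\to0$. Moreover, $L^{-1}\int_0^\infty\int_{\R^3}|h_\e|^2\,dxdt\to0$.
\end{theorem}

In the original time variable, the normal speed and the lifetime of the loop are therefore asymptotic to
\[
\frac\lambda4|\log\e|\log|\log\e|\;\kappa\qquad\text{and}\qquad\frac{2|\Omega_0|}{\pi\lambda|\log\e|\log|\log\e|},
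\]
where $\kappa$ is the curvature. In physical units the factor $\lambda/4$ becomes the elastic constant divided by four times the shear viscosity. The rotational viscosity drops out, and asymptotically all the energy is dissipated by the fluid. We do not treat inertia or non-planar loops, and for $\lambda>\lambda_0$ we obtain only the order of the speed.

The double logarithm has a simple origin. The line pulls on the fluid with force $\lambda\pi L\kappa$ per unit length. Within distance about $1/L$ of the line, the director locks the fluid to it. The defect thus acts as a slender body of radius $1/L$ rather than $\e$, and such a body has drag coefficient $4\pi/\Lambda$ (c.f. \cite{Cox}).

The proof uses a relative energy of the type introduced by Fischer-Laux-Simon \cite{FLS}. The locking is established in Lemma \ref{transport}. The slender-body drag comes from a sharp capacity estimate in Proposition \ref{test}. The main difficulty lies at distances larger than $1/L$, where the phase of $u$ is advected much faster than it diffuses. The energy law alone allows a layer of strongly distorted phase to surround the line and carry a fixed fraction of its force. We exclude such a layer in Section 4. The distortion travels with the fluid, and outside the locked region the fluid is swept past the line.

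Section 2 contains a priori estimates for the phase and the defect cores. In Section 3, we study the Stokes flow generated by the defect and prove Theorem \ref{thm1}. In Section 4, we estimate the stress of the phase and prove Theorem \ref{thm2}.

\section{A priori estimates}

From now on $(v,u)$ denotes the rescaled pair $(U^{-1}v_\e,u_\e)(x,t/U)$, and we drop the index $\e$. Fix $t_1<t_*$ and a small $\delta>0$. The constants $c_0,C_0$ are absolute. The constants $c,C$ may depend on $\lambda$, $\Gamma_0$ and $t_1$, but not on $\e$ or $\delta$, while $C_\delta$ may also depend on $\delta$. The symbol $o(1)$ refers to $\e\to0$ with $\delta$ fixed, uniformly in time. We use the two lengths
\[
r=(L\Lambda)^{-1},\qquad\ell=L^{-20}.
\]

Let $F=(1-|u|^2)^2/4\e^2$ and $T=eI-\na u\odot\na u$, so that $\na\cdot T=-\na u\cdot h$. Set
\[
\langle v,w\rangle=\frac\Lambda{4\pi}\int_{\R^3}\na v:\na w,\qquad\|v\|_*^2=\langle v,v\rangle.
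\]
The system becomes
\begin{equation}\label{sys}
\p_tu+v\cdot\na u=U^{-1}h,\qquad\langle v,w\rangle=-\frac1{\pi L}\int_{\R^3}T:\na w
\end{equation}
for all divergence-free $w\in\dot H^1$. Define $D_h=\|h\|_2^2/(\pi LU)$ and $D=\|v\|_*^2+D_h$. Then
\begin{equation}\label{diss}
\|h\|_2^2=\tfrac\pi4\lambda L^2\Lambda D_h,\qquad U^{-1}\|h\|_2+\|\na v\|_2\le C(D/\Lambda)^{1/2}.
\end{equation}

\begin{lemma}\label{energy}
For all $t\ge0$ we have $E(t)+\int_0^tD\,dt=E(0)$.
\end{lemma}
\begin{proof}
Since $u$ is bounded and $\na^2u\in L^2$, we have $\na u\in L^4$ in space-time. Differentiate the first equation of \eqref{sys}, mollify, and multiply by the mollified $\na u$. The commutator with $v\cdot\na$ tends to zero in $L^{4/3}$ by \cite[Lemma II.1]{DL}. Adding the equation for $F$ gives $\frac d{dt}\int e=-U^{-1}\|h\|_2^2+\int T:\na v$. Now take $w=v$ in \eqref{sys}.
\end{proof}

Let $\Po_z$ be the Poisson operator on $\R^2$, with symbol $e^{-z|\omega|}$, and let $\Dk f=f(\cdot+k)-f$. We will use
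\begin{equation}\label{douglas}
\|f\|^2_{\dot H^{1/2}}=\int|\omega||\hat f|^2d\omega=\int_\Hs|\na\Po_zf|^2=\frac1{4\pi}\int_{\R^2}\frac{\|\Dk f\|_2^2}{|k|^3}\,dk.
\end{equation}

The condition $u^2\ge0$ gives a bounded phase in $\Hs$. Fix a smooth function $\Theta$ from the closed upper half-disc to $[0,\pi]$ that equals the argument where $|u|\ge\frac12$. Put
\[
\vartheta=\Theta(u),\quad j=u^1\na u^2-u^2\na u^1,\quad Z=\na\vartheta-j,\quad\chi^0=\vartheta(\cdot,0)/\pi.
\]
Then $|Z|\le C(1-|u|^2)|\na u|$, $|\na\cdot j|\le|h|$, and $|\p_t\vartheta+v\cdot\na\vartheta|\le C|h|/U$. Decompose
\[
\vartheta=\vartheta^H+\varphi,\qquad\vartheta^H=\pi\Po_z\chi^0,
\]
and extend $\varphi$ oddly in $z$. A subscript $\ell$ denotes radial mollification at scale $\ell$. Let $\chi=(\chi^0)_\ell$, mollified in $\R^2$, and write
\[
dm=|\na\chi|\,dy,\qquad\nu=-\na\chi/|\na\chi|.
\]

\begin{lemma}\label{phase}
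We have
\begin{gather}
\|Z\|_{L^1(\Hs)}+|\{0<\chi^0<1\}|\le C\e L,\qquad\|\chi-\chi^0\|_1+\int\chi(1-\chi)\le CL\ell,\label{Z}\\
\|\Delta\varphi_\ell\|_2+\|\na\varphi_\ell\|_4^2\le C_0L(\lambda\Lambda D_h)^{1/2}+o(1).\label{L4}
\end{gather}
In particular, $\|\chi-1_{\Omega_\e}\|_1=o(1)$.
\end{lemma}
\begin{proof}
The energy bound gives $\int(1-|u|^2)|\na u|\le C\e L$. This controls $Z$, and also the integral of $(1-|u|^2)^2$ over $\{z=0\}$. On that plane $\chi^0\in\{0,1\}$ wherever $|u|\ge\frac12$, so the first part of \eqref{Z} follows. Since $\|\chi^0\|^2_{\dot H^{1/2}}\le CL$ and $\dot H^{1/2}\subset L^4$, we obtain
\begin{equation}\label{crude}
|\{\chi^0\ne0\}|\le CL^2,\qquad\|\Dk\chi^0\|_1\le CL|k|\quad\text{for }|k|\ge\e.
\end{equation}
This gives the second part of \eqref{Z}.

We have $\Delta\varphi=\na\cdot j+\na\cdot Z$ in $\Hs$, and the reflected equation holds in $\R^3$. Hence $\|\Delta\varphi_\ell\|_2\le\|h\|_2+C\e L\ell^{-5/2}$. Since $|\varphi|\le\pi$, \eqref{L4} follows from \eqref{diss} and the inequality $\|\na f\|_4^2\le C_0\|f\|_\infty\|\Delta f\|_2$.
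\end{proof}

The next lemma is a quantitative form of the line tension effect of Alberti-Bouchitt\'e-Seppecher \cite{ABS}.

\begin{lemma}\label{perimeter}
Let $\eta:\R^3\to[0,1]$ be even in $z$, with $\|\na\eta\|_\infty\le L^2$ and $\|\na\eta\|_2\le\Lambda$. Then $\int\eta^2\,dm\le\int\eta^2\,d\mu+o(1)$.
\end{lemma}
\begin{proof}
Let $f=\eta(\cdot,0)\chi^0$, $\ell_0=\e L^2$ and $X=\na\Po_{z+\ell_0}f$. Then $X$ is divergence-free and $|X|\le C/\ell_0$. By \eqref{Z},
\[
\pi\|X\|_{L^2(\Hs)}^2\le\int_\Hs\na(\eta\vartheta)\cdot X\le\big(\|\eta j\|_{L^2(\Hs)}+\pi\Lambda\big)\|X\|_{L^2(\Hs)}+o(1).
\]
By symmetry $\int_\Hs\eta^2|j|^2\le\pi L\int\eta^2d\mu$. Therefore
\[
\frac\pi L\|\Po_{\ell_0}f\|^2_{\dot H^{1/2}}\le\int\eta^2d\mu+o(1).
\]
We have $\|f-\Po_{\ell_0}f\|_2^2\le C\e L^3$, and $\|\na^2\chi\|_1\le CL/\ell$ by \eqref{crude}. For $\e L^5\le|k|\le\ell L^{-2}$, it follows from \eqref{Z} and \eqref{crude} that
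\[
\|\Dk\Po_{\ell_0}f\|_2^2\ge\int\eta^2|\Dk\chi^0|-o(1)|k|\ge\int\eta^2|k\cdot\na\chi|-o(1)|k|.
\]
Insert this in \eqref{douglas}. The angular integral of $|\cos|$ is $4$, and the range of $|k|$ has logarithmic length $L(1+o(1))$. The lemma follows.
\end{proof}

In particular $m(\R^2)\le C$. By the Sobolev inequality and \eqref{Z}, $\|\chi\|_1\le C$. For $p\ge1$ we also obtain
\begin{equation}\label{shift}
\|\Dk\chi\|_p^p\le C\min\{|k|,1\},\quad\|\Dk\chi^0\|_p^p\le C(|k|+r),\quad\|\Po_s\chi-\chi\|_2^2\le Cs.
\end{equation}

Next we show that the line moves with the fluid at scale $r$. For a function $f$ on $\Hs$, let $\bar f_s(y)$ be its average over $B_s(y)\times(s,2s)$ against a fixed smooth rescaled kernel. We write $\bar v_s$ for the average of $v'$. For $0\le z\le s$, the trace and Poincar\'e inequalities give
\begin{equation}\label{trace}
s^{-1/2}\|v'(\cdot,z)-\bar v_s\|_2+s^{1/2}\|\na\bar v_s\|_2+\|\bar v_s\|_4+\|v(\cdot,0)\|_4\le C\|\na v\|_2.
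\end{equation}
Fix a smooth nondecreasing $\Psi$ with $\Psi=0$ on $(-\infty,\frac14]$ and $\Psi=1$ on $[\frac34,\infty)$. Set $\psi=\Psi(\bar\vartheta_r/\pi)$.

\begin{lemma}\label{transport}
We have $\|\psi-\chi\|_2=o(1)$. Suppose that a function $\Phi$ and a vector field $a$ on $\R^2$ satisfy $|\Phi|\le A$ and $\|\na\cdot(\Phi(\bar v_r-a))\|_2\le Ar^{-1/2}\|\na v\|_2$. Then
\[
\Big|\int\Phi(\p_t\psi+a\cdot\na\psi)+\int\Phi\,(v'(\cdot,0)-a)\cdot\na\Po_r\chi\Big|\le CA\Lambda^{-1/2}(1+D).
\]
\end{lemma}
\begin{proof}
Let $B=\{|\bar\vartheta_r/\pi-\chi^0|\ge\frac14\}\cup\{0<\chi^0<1\}$. Outside $B$ we have $\psi=\chi^0$ and $\Psi'(\bar\vartheta_r/\pi)=0$. The Poincar\'e inequality gives $|B|\le CrL=o(1)$, which proves the first claim.

A better bound follows from $\vartheta=\vartheta^H+\varphi_\ell+(\varphi-\varphi_\ell)$. By \eqref{shift}, the $r$-average of $\vartheta^H$ differs from $\pi\chi^0$ by $O(r^{1/2})$ in $L^2$. Since $\varphi_\ell(\cdot,0)=0$, the fourth power of the $r$-average of $\varphi_\ell$ has integral at most $Cr^3\|\na\varphi_\ell\|_4^4$. Finally $\|\varphi-\varphi_\ell\|_2^2\le CL\ell^2$. Thus \eqref{L4} gives
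\begin{equation}\label{B}
|B|+\|\psi-\Po_r\chi\|_2^2\le Cr(1+D/\Lambda).
\end{equation}

Average the equation for $\vartheta$, and use $|\vartheta|\le\pi$, $\na\cdot v=0$ and $v^3(\cdot,0)=0$. This bounds $|\p_t\bar\vartheta_r+\bar v_r\cdot\na\bar\vartheta_r|$ by a constant times the mean of $U^{-1}|h|+|\na v|$ over $B_r(y)\times(0,2r)$. By \eqref{diss} and \eqref{B},
\[
\|\p_t\psi+\bar v_r\cdot\na\psi\|_1\le C(|B|/r)^{1/2}(D/\Lambda)^{1/2}\le C\Lambda^{-1/2}(1+D).
\]
In $\int\Phi(\bar v_r-a)\cdot\na\psi$, replace $\psi$ by $\Po_r\chi$, integrating by parts and using \eqref{B}. Then replace $\bar v_r$ by $v'(\cdot,0)$, using \eqref{trace} and $\|\na\Po_r\chi\|_2\le Cr^{-1/2}$. Both errors have the required size.
\end{proof}

Finally we locate the cores $S=\{x:|u(x)|\le\frac12\}$. The argument adapts the $\eta$-ellipticity proof of Bethuel-Brezis-Orlandi \cite{BBO} to $h\in L^2$.

\begin{lemma}\label{cores}
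Fix $D_*$. For small $\e$, the following hold at almost every time with $D\le D_*$.
\begin{enumerate}
\item[(a)] $S\subset\{|z|\le\ell\}$.
\item[(b)] $\mu(B_s(x))+s^2L^{-1}\int_{B_s(x)}|h|^2\ge cs$ for $x\in S$ and $s\ge\ell$.
\item[(c)] On $\Hs\cap\{\dist(\cdot,S)>10\ell\}$ we have $e\le2|\na\vartheta^H|^2+2|\na\varphi_\ell|^2+e'$, where $\|e'\|_1\le L^{-30}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given center, let $\theta(s)=s^{-1}\int_{B_s}e$ and $\Pi(s)=s^{-1}\int_{B_s}F$. The Pohozaev identity gives $\theta'\ge2\Pi/s-\|h\|_{L^2(B_s)}(2\theta/s)^{1/2}$. Hence
\begin{equation}\label{mono1}
\theta(s')^{1/2}\le\theta(s)^{1/2}+(2s)^{1/2}\|h\|_{L^2(B_s)}\qquad(s'\le s).
\end{equation}
In particular $\theta\le L^3$ for $s\le1$, and
\begin{equation}\label{mono2}
\theta(s')+2\int_{s'}^s\Pi(\rho)\frac{d\rho}\rho\le\theta(s)+o(1)\qquad(s'\le s\le\ell).
\end{equation}

Put $N=(1-|u|^2)|\na u|^2$, so that $|\na u|^2\le|j|^2+|\na|u|^2|^2+N$. For $s\ge\e$ we have
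\begin{equation}\label{mod}
\int_{B_s}\big(N+|\na|u|^2|^2\big)\le C\Big(\int_{B_{2s}}F+\e^2s^{-1}+\e^2\|h\|_2^2\Big).
\end{equation}
For $N$, this follows from H\"older's inequality, the bound $|\Delta u|\le|h|+2\sqrt F/\e$, and
\[
\|\na u\|^2_{L^4(B_{3s/2})}\le C\big(\|\Delta u\|_{L^2(B_{2s})}+s^{-1/2}\big).
\]
For the other term, test the equation for $|u|^2$ with $1-|u|^2$ times a squared cut-off.

We claim that there is $\eta_0>0$ such that
\begin{equation}\label{clear}
\theta(\e^{1/4})\ge\eta_0L\qquad\text{for every center }x\in S.
\end{equation}
Suppose not, and let $\sigma<\frac18$. By \eqref{mono2}, some $s\in[\e^{1/2},\e^{1/4}]$ satisfies
\[
\theta(s)-\theta(\sigma s)+\Pi(s/2)\le C\eta_0|\log\sigma|+o(1).
\]
Let $\tilde j=j/|u|^2$ where $|u|\ge\frac12$, extended as $j$ times a smooth function of $|u|^2$. Then $|\curl\tilde j|+|\tilde j-j|^2\le CN$.

The Newton potential of $N1_{B_{s/4}}$ is at most $C(1+\theta(s))$. To see this, sum \eqref{mod} over dyadic radii $\rho\ge\e$ and use \eqref{mono2}. For $\rho\le\e$, use $\int_{B_\rho}|\na u|^2\le C\rho^{3/2}\e^{-1/2}$. By the Hodge decomposition, $j$ is therefore the sum on $B_{s/4}$ of a harmonic field and a field with squared $L^2$ norm at most
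\[
C(1+\theta(s))\int_{B_{s/4}}N+Cs^2\|h\|_2^2.
\]
Together with \eqref{mod}, this gives
\[
\theta(\sigma s)\le C\sigma^2\theta(s)+C\sigma^{-1}(1+\theta(s))\big(\Pi(s/2)+o(1)\big).
\]
Fix $\sigma$ small and then $\eta_0$ small. We obtain $\theta(s)\le C\eta_0+o(1)$, and the same bound for $\theta(\e)$. But the $C^{1/2}$ seminorm of $u$ on $B_\e(x)$ is at most $C\e^{-1/2}$ by elliptic estimates, so $x\in S$ forces $\theta(\e)\ge c$. This contradiction proves \eqref{clear}. Part (b) follows from \eqref{clear} and \eqref{mono1}.

For (a), let $B_\ell(x)\subset\Hs$. Test the equation for $\na\cdot j$ with the bounded function $\vartheta$ times a squared cut-off, and use $j\cdot\na\vartheta\ge|j|^2-CN$. With \eqref{mod} and \eqref{mono2} we get
\[
\theta(s)\le C(1+\Pi(4s))\le C\big(1+\theta(8s)-\theta(s)\big)\qquad(\e\le s\le\ell/8).
\]
Iterating from $\theta(\ell)\le L^3$ gives $\theta(\e^{1/4})\le C$. Hence $x\notin S$ by \eqref{clear}.

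For (c), write $u=\rho e^{i\alpha}$ on balls of radius $\ell$ that miss $S$. The equation $\na\cdot(\rho^2\na\alpha)=\na\cdot j$ is uniformly elliptic. By Meyers' estimate \cite{Me}, $\na\alpha$ is bounded by a power of $L$ in some $L^p$ with $p>2$. Since $\|1-\rho^2\|_2^2\le C\e^2L$, H\"older's inequality gives $\int(1-\rho^2)|\na\alpha|^2\le\e^c$ on $\{\dist(\cdot,S)>2\ell\}$. Testing the equation for $\rho$ with $1-\rho$ times a squared cut-off then gives
\[
\int_{\{\dist(\cdot,S)>5\ell\}}\big(F+|\na\rho|^2+|Z|^2\big)\le\e^c.
\]
Finally, $\varphi-\varphi_\ell$ is the convolution of $\Delta\varphi$ with the Newton kernel minus its mollification, and this difference is supported in $B_\ell$. Hence $\na(\varphi-\varphi_\ell)$ has $L^2$ norm at most $C\ell\|h\|_2+\e^c$ on $\{\dist(\cdot,S)>10\ell\}$. This proves (c).
\end{proof}

\section{The Stokes flow generated by the defect}

For $f$ on $\R^2$, define the divergence-free field $\W f$ by its Fourier transform in $y$:
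\[
\widehat{\W f}=\frac\pi\Lambda\Big(\frac{i\omega}{|\omega|}(1-|\omega||z|),\ |\omega|z\Big)e^{-|\omega|(|z|+r)}\hat f.
\]
It solves the Stokes equations with force $\frac{4\pi}\Lambda\na'\Po_rf$ on the plane $\{z=0\}$. Thus, for divergence-free $b\in\dot H^1$,
\begin{equation}\label{riesz}
\langle b,\W f\rangle=\int b'(\cdot,0)\cdot\na\Po_rf,\qquad\|\W f\|_*^2=\frac\pi\Lambda\|\Po_rf\|^2_{\dot H^{1/2}}.
\end{equation}
Set $W=\W\chi$, $H=\Po_{z+r}\chi$, and
\[
K_\sigma(y)=\inf_{a\in\R}\int\frac{|\chi(y')-a|}{(\sigma+|y-y'|)^3}\,dy',\qquad\mathsf k_\sigma(y)=\sigma^{-2}(1+|y|/\sigma)^{-5/2}.
\]

\begin{lemma}\label{stokes}
In $\Hs$ we have $|\na H|+\Lambda|\na W|\le C_0K_{z+r}$. For $p=\frac43$ and $p=2$,
\begin{equation}\label{K}
\|K_\sigma\|_p\le C\sigma^{-1}\min\{\sigma,1\}^{1/p},\qquad\sigma K_\sigma^2\le C_0\,\mathsf k_\sigma*m.
\end{equation}
For $\Phi\in C_c^\infty(\R^2)$, with constants depending on $\Phi$,
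\begin{gather}
\|\W(\Phi\chi)\|_*^2\le\int\Phi^2dm+o(1),\qquad\|\na\W(\Phi\chi)-\Phi\na W\|_2\le C/\Lambda,\label{Wnorm}\\
\Big|\int\Phi\,\p_t\psi+\langle v,\W(\Phi\chi)\rangle\Big|\le C\Lambda^{-1/2}(1+D).\label{flux}
\end{gather}
\end{lemma}
\begin{proof}
At height $z$, both $\na H$ and $\Lambda\na W$ are convolutions of $\chi$ with kernels of mean zero bounded by $C_0(z+r+|y|)^{-3}$. This gives the pointwise bound. The first part of \eqref{K} follows from \eqref{shift} on taking $a=\chi(y)$.

For the second part, let $a$ be the mean of $\chi$ on $B_\sigma(y)$ and let $R_n=2^n\sigma$. Since $0\le\chi\le1$, the Poincar\'e inequality gives
\[
K_\sigma(y)\le C_0\sum_{n\ge0}R_n^{-3/2}\,m(B_{R_n}(y))^{1/2}.
\]
Now apply the Cauchy-Schwarz inequality with weights $2^{-n/2}$.

For $|k|\le1$ we have $\|\Dk(\Phi\chi)\|_2^2\le\int\Phi^2|k\cdot\na\chi|+C|k|^{3/2}$. Also $\|\Dk\Po_r(\Phi\chi)\|_2^2\le C\min\{|k|^2/r,1\}$. Since $|\log r|=\Lambda(1+o(1))$, \eqref{douglas} and \eqref{riesz} give the first part of \eqref{Wnorm}. By the kernel bound, the commutator in the second part has $L^2(dy)$ norm at most $C\Lambda^{-1}(1+|z|)^{-1}\log(2+1/|z|)$, which is square integrable in $z$.

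Finally, $\na\Po_r(\Phi\chi)-\Phi\na\Po_r\chi$ is bounded in $L^{4/3}$. So \eqref{flux} follows from \eqref{trace}, \eqref{riesz} and Lemma \ref{transport} with $a=0$.
\end{proof}

We now introduce the relative energy. For $t\le t_1$, parametrize $\Gamma_t$ by $\Gamma(t,\alpha)$ with $\p_t\Gamma=-\kappa n$, where $n$ is the outer normal. Let $\tau$ be the unit tangent and $d$ the signed distance to $\Gamma_t$, positive outside. Choose smooth compactly supported fields $\xi,Y$ on $\R^2$ such that $|\xi|\le1-c\min\{d^2,1\}$ and, at points $\Gamma+dn$ near $\Gamma_t$,
\[
\xi=(1-d^2)n,\qquad Y=\p_t\Gamma+d\,\p_tn.
\]
Put $\phi=\na\cdot\xi$. Near $\Gamma_t$, $Y$ is the velocity of the coordinates $(\alpha,d)$, and so
\begin{equation}\label{geom}
\p_t\xi+Y\cdot\na\xi-\xi\cdot\na Y=0,\quad n\cdot\p_nY=0,\quad\tau\cdot\p_nY+n\cdot\p_\tau Y=O(d).
\end{equation}
On $\Gamma_t$ we have $\phi=\kappa$, $Y=-\kappa n$ and $\na\cdot Y=-\kappa^2$. Define
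\[
\E=E-\int\chi\phi=\big(E-m(\R^2)\big)+\int(1-\xi\cdot\nu)\,dm,\qquad w^*=\W(\phi\chi),
\]
and $\E_+=\max\{\E,0\}$. By Lemma \ref{perimeter}, each of the two terms in $\E$ lies between $-o(1)$ and $\E+o(1)$.

\begin{lemma}\label{coercive}
Each of the quantities
\begin{gather*}
\int|Y+\phi\nu|^2dm,\qquad\frac1L\int_{\R^3}|(\na'u\odot\na'u):\na Y|,\\
\Big|\int\chi\,\p_t\phi+\int\big(\phi Y-(\na\cdot Y)\xi\big)\cdot\nu\,dm\Big|
\end{gather*}
is at most $C\E_++o(1)$.
\end{lemma}
\begin{proof}
The first bound follows from $1-\xi\cdot\nu\ge c(|\nu-\xi|^2+\min\{d^2,1\})$.

For the second we use the product estimate of Sandier-Serfaty \cite[Theorem 1]{SS}. It states that if $\int e(u_\e)\le CL$ and $\frac12dj_\e\rightharpoonup J$, then
\[
\Big|\int J(X,X')\Big|\le\liminf L^{-1}\|X\cdot\na u_\e\|_2\|X'\cdot\na u_\e\|_2
\]
for all continuous compactly supported fields $X,X'$. The odd extension of $\vartheta$ jumps by $2\pi\chi^0$ across $\{z=0\}$. So by \eqref{Z}, $\frac12dj$ equals $\pm\pi\,d\chi\wedge dz\,\delta_{\{z=0\}}$ up to an error that vanishes in distributions. Arguing along sequences of times, we get
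\[
\int\chi\phi\le\frac1{2\pi L}\int\big(|\xi\cdot\na'u|^2+|\p_zu|^2\big)+o(1).
\]
Hence $L^{-1}\int(|\na'u|^2-|\xi\cdot\na'u|^2)\le C\E_++o(1)$. By \eqref{geom}, this integrand dominates $c|(\na'u\odot\na'u):\na Y|$.

The third quantity is the absolute value of $\int(\p_t\xi+\phi Y-(\na\cdot Y)\xi)\cdot\nu\,dm$. The field $\na\cdot(Y\otimes\xi-\xi\otimes Y)$ is divergence-free, so we may subtract it. What remains is $\p_t\xi+Y\cdot\na\xi-\xi\cdot\na Y$, which vanishes near $\Gamma_t$.
\end{proof}

To use the Stokes equation, we need a nearly optimal test field that agrees exactly with $Y$ around all the cores.

\begin{prop}\label{test}
Fix $D_*$. For small $\e$ and almost every $t\le t_1$ with $D\le D_*$, there is a divergence-free $w\in\dot H^1$, with $|\na w|$ even in $z$, such that
\begin{gather}
\langle w,w^*\rangle=-\int\phi\,Y\cdot\nu\,dm+o(1),\qquad\|w-w^*\|_*^2\le C(\E_++\delta)+o(1),\label{w1}\\
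\Big|\langle v,w\rangle+\int(\na\cdot Y)\,\xi\cdot\nu\,dm\Big|\le\frac{C_0}L\int_\Hs|\na\varphi_\ell|^2|\na w|+C\E_++o(1).\label{w2}
\end{gather}
\end{prop}
\begin{proof}
Let $r_1=L^{-1+2\delta}$ and $r_2=L^{-1+\delta}$.

\emph{Step 1: the main curve.} By the coarea formula, there is a regular value $a\in[\frac14,\frac34]$ of $\chi$ such that $G_0=\{\chi>a\}$ satisfies $\int_{\p G_0}(1-\xi\cdot\nu)\le C\E_++o(1)$. By \eqref{Z}, $\|1_{G_0}-\chi\|_1\le CL\ell$. In particular $\p G_0$ has bounded length.

A closed curve of length $l\le c$ has $|\int\xi\cdot\nu|\le Cl^2\le l/2$. So the components of $\p G_0$ of length at most $c$ have total length at most $C\E_++o(1)$. Let $\Sigma$ be the union of the other components. There are at most $C$ of them. The divergence theorem applied to $|Y|^2\xi$ gives
\begin{equation}\label{Sigma}
\int_\Sigma|Y|^2\le\int|Y|^2dm+C\E_++o(1).
\end{equation}
Let $d_\Sigma$ and $d_S$ be the distances in $\R^3$ to $\Sigma$ and $S$. Let $\eta$ be a cut-off equal to $1$ on $\{d_\Sigma\le r_2/4\}$ and supported in $\{d_\Sigma\le r_2/2\}$. Lemma \ref{perimeter} gives
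\[
\int\eta^2d\mu\ge\int_{\p G_0}\eta^2\xi\cdot\nu-o(1)\ge\int\chi\phi-C\E_+-o(1).
\]
Therefore
\begin{equation}\label{off}
\mu(\{d_\Sigma>r_2/2\})\le C\E_++o(1).
\end{equation}
Note also that the support of $\na\chi$, which contains $\Sigma$, lies in $\{d_S\le\ell\}$.

\emph{Step 2: a capacity estimate.} For $R>r_1$ put $f_R(s)=\min\{1,\log_+(R/s)/\log(R/r_1)\}$. Define
\[
\zeta=\max\big\{f_{L^{-\delta}}(d_\Sigma),\ f_{L^{-2/3}}(10d_S)\big\}.
\]
The $s$-neighborhood of an arc of length $l$ has volume at most $\pi s^2l+\frac43\pi s^3$ \cite{Hot}. Apply this to arcs of $\Sigma$ of length about $1/\Lambda$, and integrate by parts in $s$. This gives
\[
\int_\Hs|Y|^2|\na f_{L^{-\delta}}(d_\Sigma)|^2\le\frac\pi\Lambda\Big(\int_\Sigma|Y|^2+C\delta+o(1)\Big).
\]
The second function in the definition of $\zeta$ exceeds the first only where $10d_S<d_\Sigma$. For $r_1/10\le s\le L^{-2/3}$, the part of this set with $s\le d_S\le2s$ is covered by balls $B_{5s}(x_i)$. Here $x_i\in S$, $d_\Sigma(x_i)\ge8s$, and the balls $B_s(x_i)$ are disjoint. By Lemma \ref{cores}(b) and \eqref{off}, their number is at most
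\[
Cs^{-1}\big(\E_++o(1)+s^2L\Lambda D_*\big)=Cs^{-1}(\E_++o(1)).
\]
Summing over dyadic $s$, this set contributes at most $C\Lambda^{-1}(\E_++o(1))$ to $\int|\na\zeta|^2$. The support of $\zeta$ has volume $O(L^{-2\delta})$, so derivatives falling on $Y$ are negligible.

Mollify $\zeta$ in $y$ at scale $r_1/100$, and put $g=\zeta(\cdot,0)Y$. The harmonic extension minimizes the Dirichlet integral, so \eqref{Sigma} gives
\begin{equation}\label{g}
\frac\Lambda\pi\|g\|^2_{\dot H^{1/2}}\le\int|Y|^2dm+C(\E_++\delta)+o(1).
\end{equation}
Moreover $|\na^ng|\le C_nr_1^{-n}$ and $\|\na^ng\|_2\le C_nr_1^{1/2-n}$ for $n\ge1$. By Lemma \ref{cores}(a), $g=Y$ within distance $r_1/20$ of the projection $S'$ of $S$ to the plane.

\emph{Step 3: extension.} Choose an even function $\beta$ with $\beta=0$ on $[0,r_2]$, $\beta(z)=z$ for $z\ge2r_2$, and $|\beta'|+r_2|\beta''|\le C$. Put
\[
w=(\p_zb,\,-\na'\cdot b),\qquad b=z\,\Po_{\beta(z)}g.
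\]
If $\beta(z)$ were $|z|$, Plancherel's theorem would give $\|\na w\|_2^2\le4\|g\|^2_{\dot H^{1/2}}$, because
\[
2\int_0^\infty\big(2(1-s)^2+(2-s)^2+s^2\big)e^{-2s}\,ds=4.
\]
The slab $|z|\le2r_2$ contributes at most $Cr_2/r_1$. Hence $\|w\|_*^2$ obeys the bound \eqref{g}. Also $|\na w|\le L^{10}$.

We have $\|\Po_rg-g\|_\infty=o(1)$, $\|g\|_4=o(1)$, and $g=Y$ on the support of $\na\chi$. So \eqref{riesz} gives the first part of \eqref{w1}. Expanding the square and using \eqref{Wnorm},
\[
\|w-w^*\|_*^2\le\int|Y+\phi\nu|^2dm+C(\E_++\delta)+o(1).
\]
Lemma \ref{coercive} completes the proof of \eqref{w1}.

\emph{Step 4: the stress.} On $\mathcal N=\{|z|<r_2,\ \dist(y,S')<r_2\}$ we have $w=(Y,-z\na\cdot Y)$. By \eqref{off}, $\mu(\mathcal N^c)\le C\E_++o(1)$. Together with Lemma \ref{coercive}, this gives
\[
\frac1{\pi L}\int_{\mathcal N}T:\na w=\int\na\cdot Y\,d\mu-\frac1{\pi L}\int T_{33}\na\cdot Y+O(\E_+)+o(1).
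\]
Let $\eta_0$ be an even cut-off equal to $1$ on $[-1,1]$. Test $\na\cdot T=-\na u\cdot h$ with $z\,\eta_0(z/r_2)(\na\cdot Y)e_3$. Since $r_2L^{-1}\|\na u\|_2\|h\|_2=o(1)$, the term with $T_{33}$ is $O(\E_+)+o(1)$. Lemma \ref{perimeter} with $\eta^2=\frac12\pm c\,\eta_0(z)\na\cdot Y$ shows that
\[
\int\na\cdot Y\,d\mu=\int(\na\cdot Y)\,\xi\cdot\nu\,dm+O(\E_+)+o(1).
\]

On $\Hs\setminus\mathcal N$, either $z\ge r_2$ or $\chi^0$ is constant on $B_{r_2}(y)$. In both cases
\[
|\na\vartheta^H(y,z)|\le C\int\frac{|\Dk\chi^0(y)|}{(r_2+z+|k|)^3}\,dk.
\]
By \eqref{shift},
\begin{equation}\label{harm}
\|\na\vartheta^H\|^2_{L^4(\Hs\setminus\mathcal N)}\le C/r_2=CL^{1-\delta}.
\end{equation}
Lemma \ref{cores}(c) now bounds $L^{-1}\int_{\mathcal N^c}|T||\na w|$ by the first term on the right of \eqref{w2} plus $o(1)$. Thus \eqref{w2} follows from \eqref{sys}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
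By Lemma \ref{transport}, \eqref{Wnorm} and \eqref{flux}, every $\Phi\in C_c^\infty(\R^2)$ satisfies
\begin{equation}\label{holder}
\Big|\int\Phi\,(\chi(t)-\chi(t'))\Big|\le C_\Phi\Big((t-t')\int_{t'}^tD\Big)^{1/2}+o(1)\qquad(t'\le t).
\end{equation}
Take $\Phi=\phi(0)$ and $t'=0$. By Lemma \ref{perimeter},
\[
E(t)+o(1)\ge\int\chi(t)\phi(0)\ge|\Gamma_0|-C\Big(t\int_0^tD\Big)^{1/2}-o(1).
\]
Lemma \ref{energy} then gives $\int_0^tD\le Ct+o(1)$. This proves both lower bounds in the theorem. It also gives
\[
\E(t)\le Ct+o(1),\qquad\int(\na\cdot Y)\,\xi\cdot\nu\,dm=-\int_{\Gamma_0}\kappa^2+O(t)+o(1).
\]
At a time with $D\le1$, Proposition \ref{test} and \eqref{L4} yield
\[
\int_{\Gamma_0}\kappa^2\le CD^{1/2}+Ct+o(1).
\]
Hence $D\ge c$ almost everywhere on some interval $[0,t_0]$, for small $\e$. The upper bounds follow from Lemmas \ref{energy} and \ref{perimeter} and the lower semicontinuity of the perimeter.
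\end{proof}

\section{Convergence to the curve shortening flow}

Define the relative dissipation and the work of the phase stress by
\[
\mathcal D=D_h+\|v-w^*\|_*^2,\qquad Q=\frac1L\int_\Hs|\phi||\na W||\na\varphi_\ell|^2.
\]
H\"older's inequality and \eqref{L4} give only $Q\le C(\lambda D_h)^{1/2}+o(1)$. We need a bound that is linear in $\mathcal D$.

\begin{prop}\label{coat}
For every $\lambda>0$ and $t\le t_1$,
\[
\int_0^tQ\le C_0\sqrt\lambda\int_0^t\mathcal D+C\int_0^t\E_++C\delta+o(1).
\]
\end{prop}

We first mark the places where the phase is strongly distorted. Let $s$ range over the numbers $2^nr$ in $[L^{-1+\delta},L^{-\delta}]$. There are at most $2\Lambda$ of them, and $n\ge\delta\Lambda$. Let $\|\cdot\|_s$ be the $L^2$ norm on $\{s/4<z<8s\}$. Put
\[
G=|\na\vartheta_\ell|^2,\qquad b_s=L^{-2}\|G\|_s^2.
\]
For $z>\ell$ we have $\vartheta_\ell=\vartheta^H+\varphi_\ell$. The bound \eqref{harm} holds on $\{z>r_2/4\}$ at all times, since there it uses only \eqref{shift}. Hence \eqref{L4} gives
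\begin{equation}\label{bs}
\sum_sb_s\le C_0\lambda\Lambda D_h+o(1).
\end{equation}
Let $\eta(y,z)=e^{-\delta^2\sqrt{1+|y|^2}}\eta_1(z)$, where $\eta_1\ge0$ is smooth, equals $1$ on $[1,2]$, and is supported in $(\frac12,4)$. Define
\[
q_s(y)=\frac1L\int_\Hs\eta^yG,\qquad\eta^y(y',z)=s^{-2}\eta\Big(\frac{y'-y}s,\frac zs\Big),
\]
and
\[
\gamma_s=\Psi(q_s/\delta^2),\qquad M_s=\int\gamma_s\phi^2\,dm.
\]
Since $|\na'\eta|\le\eta$, we have $|\na\gamma_s|\le C/s$. The set $A_s=\{q_s\ge\delta^2/4\}$ contains the support of $\gamma_s$. By Chebyshev's inequality and the energy bound,
\begin{equation}\label{As}
|A_s|\le C_\delta\,s\,b_s,\qquad\sum_s|A_s|\le C_\delta.
\end{equation}
For a vector field $b$, let
\[
\mathcal B(\na b)=(\na'\cdot b')\,\p_zH-\p_zb'\cdot\na'H,\qquad I_s=\int_0^{s-r}\!\!\int\gamma_s\phi\,\mathcal B(\na v)\,dydz.
\]
The quantity $I_s$ measures the flux of fluid at height $s$ past the marked part of the line. Since the marks travel with the fluid, it is small on average.

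\begin{lemma}\label{sweep}
For $t\le t_1$ we have $\Lambda^{-1}\sum_s\big|\int_0^tI_s\big|\le C_\delta\Lambda^{-1/2}$.
\end{lemma}
\begin{proof}
Put $\Phi=\gamma_s\phi$, $b=v'-\bar v_s$ and $\p^s_t=\p_t+\bar v_s\cdot\na'$. Integration by parts in $y$ gives
\[
-\frac d{dz}\int\Phi\,b\cdot\na'H=\int\Phi\,\mathcal B(\na v)+\int(b\cdot\na\Phi-\Phi\na\cdot\bar v_s)\,\p_zH.
\]
Integrate over $0<z<s-r$, and use \eqref{trace} and $\|\na H(\cdot,z)\|_2\le C(z+r)^{-1/2}$. This shows that $\int\Phi\,b(\cdot,0)\cdot\na\Po_r\chi=I_s+O(\|\na v\|_2)$. By Lemma \ref{transport} with $a=\bar v_s$,
\begin{equation}\label{Is}
I_s=-\frac d{dt}\int\Phi\psi+\int\psi\,(\p_t^s\Phi+\Phi\na\cdot\bar v_s)+O\big(\Lambda^{-1/2}(1+D)\big).
\end{equation}
By \eqref{As}, $\sum_s|\int\Phi\psi|\le C_\delta$ at all times. It therefore suffices to prove
\begin{equation}\label{goal}
\sum_s\int_{A_s}\big(1+|\bar v_s|+|\na\bar v_s|+|\p_t^sq_s|\big)\le C_\delta(1+D).
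\end{equation}
The first three terms are handled by \eqref{trace}, \eqref{bs}, \eqref{As} and the bound $\|\na\bar v_s\|_2\le Cs^{-1/2}\|\na v\|_s$.

For the last term, put $R=\p_t\vartheta_\ell+v_\ell\cdot\na\vartheta_\ell$. Since $\vartheta$ is bounded, $|R|$ is at most a constant times the mean of $U^{-1}|h|+|\na v|$ over a ball of radius $\ell$. Differentiating the equation for $\vartheta_\ell$ gives
\begin{align*}
L\,\p_t^sq_s(y)={}&\int G\,\big(v_\ell-(\bar v_s(y),0)\big)\cdot\na\eta^y-2\int\eta^y\,\na v_\ell:(\na\vartheta_\ell\otimes\na\vartheta_\ell)\\
&-2\int R\,\big(\eta^y\Delta\vartheta_\ell+\na\eta^y\cdot\na\vartheta_\ell\big).
\end{align*}
Integrate over $y\in A_s$. In the first term use the Poincar\'e inequality in the slab. In the last term use $|\na\vartheta_\ell|/s\le G+s^{-2}$, \eqref{As} and $s\ge1/L$. We obtain
\[
\int_{A_s}|\p_t^sq_s|\le\frac{C_\delta}L\big(\|G\|_s+\|\Delta\varphi_\ell\|_s\big)\big(U^{-1}\|h\|_s+\|\na v\|_s+\|v^3/z\|_s\big).
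\]
Sum over $s$. By \eqref{L4} and \eqref{bs}, the first factor has $\ell^2$ norm at most $CL(\Lambda(1+D))^{1/2}$. By \eqref{diss} and Hardy's inequality for $v^3$, the second has $\ell^2$ norm at most $C(D/\Lambda)^{1/2}$. This proves \eqref{goal}.
\end{proof}

For the flow $w^*$, the same flux is bounded below by a multiple of $M_s$. So the line can be marked only where $v$ differs from $w^*$.

\begin{lemma}\label{marked}
For $t\le t_1$,
\[
\int_0^t\frac1\Lambda\sum_sM_s\le C_0\int_0^t\mathcal D+C\int_0^t\E_++o(1).
\]
\end{lemma}
\begin{proof}
Fix $s=2^nr$, and let $\Phi_0=\gamma_s\phi^2$. For $r\le\sigma\le s$ put $H_\sigma=\Po_\sigma\chi$ and $\epsilon_\sigma=C(\sigma/s)^{1/4}+o(1)$. Since $|\na\Phi_0|\le C/s$, \eqref{K} gives
\begin{equation}\label{up}
\sigma\int\Phi_0K_\sigma^2\le C_0M_s+\epsilon_\sigma.
\end{equation}
We claim the reverse inequality
\begin{equation}\label{low}
\sigma\int\Phi_0|\na'H_\sigma|^2\ge c_0M_s-C\E_+-\epsilon_\sigma.
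\end{equation}
We have pointwise
\begin{gather*}
1_{\{1/4<H_\sigma<3/4\}}+|\Psi(H_\sigma)-\chi|\le C_0\big(|H_\sigma-\chi|^2+\chi(1-\chi)\big),\\
|H_\sigma-\chi|^2\le C_0\int\sigma^{-2}(1+|k|/\sigma)^{-7/2}|\Dk\chi|\,dk.
\end{gather*}
Also $\int\Phi_0|\Dk\chi|\le|k|(M_s+C\min\{1,|k|/s\})$. Hence
\[
\int\Phi_01_{\{1/4<H_\sigma<3/4\}}\le\sigma(C_0M_s+\epsilon_\sigma),\qquad\|\Psi(H_\sigma)-\chi\|_1\le C\sigma.
\]
It follows that
\begin{align*}
M_s-C\E_+-o(1)&\le\int\chi\,\na\cdot(\Phi_0\xi)\le\int\Phi_0|\na\Psi(H_\sigma)|+C\sigma/s\\
&\le C_0\Big(\sigma\int\Phi_0|\na'H_\sigma|^2\Big)^{1/2}(M_s+\epsilon_\sigma)^{1/2}+C\sigma/s.
\end{align*}
Young's inequality gives \eqref{low}.

The definition of $W$ gives, in $\Hs$,
\[
\p_zW'=-\frac\pi\Lambda(2\na'H+z\na'\p_zH),\qquad\na'\cdot W'=\frac\pi\Lambda(\p_zH+z\p_z^2H).
\]
Therefore
\[
\mathcal B(\na W)=\frac\pi\Lambda\Big(|\p_zH|^2+2|\na'H|^2+\frac z2\p_z|\na H|^2\Big).
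\]
Integrate the last term by parts in $z$. The boundary term is nonnegative, so \eqref{low} yields
\[
\int_0^{s-r}\!\!\int\Phi_0\,\mathcal B(\na W)\ge\frac1\Lambda\int_r^s\!\!\int\Phi_0|\na'H_\sigma|^2\,dyd\sigma\ge\frac n\Lambda(c_0M_s-C\E_+)-o(1).
\]
Let $a_i$ be the $L^2$ norm of $\na v-\phi\na W$ on $\{2^{i-1}r\le z+r\le2^ir\}$. By \eqref{Wnorm},
\[
\Lambda\sum_ia_i^2\le C_0\mathcal D+o(1).
\]
By Lemma \ref{stokes} and \eqref{up},
\[
\Big|I_s-\int_0^{s-r}\!\!\int\Phi_0\,\mathcal B(\na W)\Big|\le C_0M_s^{1/2}\sum_{i=1}^na_i+o(1)(1+D).
\]
Since $n\ge\delta\Lambda$, Young's inequality gives
\[
\frac{c_0}2M_s\le\frac\Lambda nI_s+C_0\Big(\frac\Lambda n\sum_{i=1}^na_i\Big)^2+C\E_++o(1)(1+D).
\]
Now sum over $s$, divide by $\Lambda$ and integrate in time. The first term is $o(1)$ by Lemma \ref{sweep}. The second is controlled by Hardy's inequality $\sum_n(\frac1n\sum_{i\le n}a_i)^2\le4\sum_ia_i^2$.
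\end{proof}

\begin{proof}[Proof of Proposition \ref{coat}]
By \eqref{K}, the squared $L^2$ norm of $\na W$ outside the slabs $\{s\le z\le2s\}$ is at most $C(\delta+o(1))/\Lambda$. By \eqref{L4}, that region contributes at most $\sqrt\lambda D_h+C\delta+o(1)(1+D)$ to $Q$.

In the slabs, use $|\na\varphi_\ell|^2\le2G+2|\na\vartheta^H|^2$. The second term contributes $o(1)$ by \eqref{harm}. Let $p_s(y)$ be the mean of $L^{-1}\int_s^{2s}G\,dz$ over $B_s(y)$, so that $\|p_s\|_2^2\le sb_s$. The function $K_\sigma(y)$ changes by at most a bounded factor when $\sigma$ is doubled or $y$ is moved by $\sigma$. So it remains to estimate
\[
\frac1\Lambda\sum_s\int(|\phi|+Cs)K_s\,p_s\,dy.
\]
On $\{p_s<\delta^2\}$, the integral is at most
\[
C\|K_s\|_{4/3}\,\delta\,\|p_s\|_2^{1/2}\le C\delta\,b_s^{1/4}.
\]
If $p_s(y)\ge\delta^2$, then $q_s\ge\delta^2$ on $B_{s/\delta^2}(y)$, and so $\gamma_s=1$ on that ball. The kernel $\mathsf k_s$ has mass at most $C_0\delta$ outside $B_{s/\delta^2}$. By \eqref{K}, the integral over $\{p_s\ge\delta^2\}$ is therefore at most
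\[
C_0\,b_s^{1/2}\big(M_s+C\delta+o(1)\big)^{1/2}.
\]
Summing and using \eqref{bs}, we obtain
\[
Q\le C_0\sqrt\lambda\Big(D_h+\frac1\Lambda\sum_sM_s\Big)+(C\delta+o(1))(1+D).
\]
Lemmas \ref{energy} and \ref{marked} complete the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
By \eqref{data}, $\E(0)=o(1)$. Lemmas \ref{energy} and \ref{transport} and \eqref{flux} give, for $t\le t_1$,
\[
\E(t)\le\int_0^t\mathcal R+o(1),\qquad\mathcal R=-D+\langle v,w^*\rangle-\int\chi\,\p_t\phi.
\]
Since $\|w^*\|_*\le C$, we have $\mathcal R\le-D+CD^{1/2}+C$ and $\mathcal D\le2D+C$. Fix $D_*$ so large that $\mathcal R\le-\frac14\mathcal D$ whenever $D>D_*$.

At a time with $D\le D_*$, take $w$ from Proposition \ref{test}. By Lemma \ref{coercive}, \eqref{w1} and \eqref{w2},
\[
\mathcal R\le-D_h-\langle v-w,v-w^*\rangle+\frac{C_0}L\int_\Hs|\na\varphi_\ell|^2|\na w|+C\E_++o(1).
\]
By \eqref{L4} and \eqref{Wnorm}, the third term is at most $C_0Q+CD_h^{1/2}\|w-w^*\|_*+o(1)$. Young's inequality and \eqref{w1} now show that, at almost all times,
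\[
\mathcal R\le-\tfrac14\mathcal D+C_0Q+C(\E_++\delta)+o(1).
\]
Apply Proposition \ref{coat}. If $\lambda$ is at most a suitable absolute constant $\lambda_0$, then
\[
\E(t)+\frac18\int_0^t\mathcal D\le C\int_0^t\E_++C\delta+o(1).
\]
The constant $C$ does not depend on $\delta$. We apply Gronwall's inequality, let $\e\to0$, and then let $\delta\to0$. This gives
\begin{equation}\label{final}
\sup_{[0,t_1]}|\E|+\int_0^{t_1}\mathcal D\to0.
\end{equation}

Let $t_\e\to t\le t_1$. The functions $\chi(t_\e)$ are bounded in $BV$. By \eqref{Z} and \eqref{final}, every $L^1_{loc}$ limit is the indicator of a set of finite area whose reduced boundary lies in $\Gamma_t$. Such a set is $\Omega_t$ or is empty. By \eqref{data} and the equicontinuity \eqref{holder}, it is $\Omega_t$. Outside a large ball the mass of $m$ tends to zero, so the Sobolev inequality gives convergence in $L^1(\R^2)$.

It follows that $E(t)=\E(t)+\int\chi\phi\to|\Gamma_t|$. By Lemma \ref{perimeter}, every limit of $\mu(t)$ is at least $\mathcal H^1|_{\Gamma_t}$. The total masses agree, so the two measures are equal.

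Finally, let $t_1\to t_*$. For $t\ge t_1$, Lemma \ref{energy} gives $E(t)+\int_{t_1}^tD\le|\Gamma_{t_1}|+o(1)$, and $|\Gamma_{t_1}|\to0$. With Lemma \ref{perimeter} and the Sobolev inequality, this proves the assertions for $t\ge t_*$. With \eqref{final}, it also gives $\int_0^\infty D_h\to0$, which is the last assertion in the original time variable.
\end{proof}

\end{document}
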